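\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=magenta]{hyperref}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dimH}{\operatorname{dim}_{\mathcal{H}}}
\newcommand{\diam}{\operatorname{diam}}

\title{A uniform dimension theorem for Riemann's non-differentiable function}
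\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The complex version $\phi$ of Riemann's non-differentiable function models the trajectory of a corner of a polygonal vortex filament. We prove that it satisfies a deterministic analogue of Kaufman's theorem for planar Brownian motion: $\dim\phi(E)=\frac43\dim E$ for every subset $E$ of an explicit set of times of full measure. We also compute the multifractal spectrum of the trajectory. The times with H\"older exponent $\alpha$ are mapped to a set of dimension $\min\{\frac{4\alpha-2}{\alpha},\frac1{3(1-\alpha)}\}$, so there is a phase transition at $\alpha=2/3$. Finally, the trajectory meets every $C^1$ curve in dimension at most $2/3$, and is therefore purely unrectifiable.
\end{abstract}

\maketitle

\section{Introduction}\label{S_Intro}

The series
\[
R(x)=\sum_{n=1}^\infty\frac{\sin(n^2x)}{n^2},\qquad x\in\R,
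\]
which Weierstrass attributed to Riemann, is differentiable only at the points $\pi p/q$ with $p$ and $q$ odd \cite{Hardy,Gerver,Gerver2}. Duistermaat \cite{Duistermaat} derived its self-similarity from that of Jacobi's theta function, Jaffard \cite{Jaffard} found its H\"older exponent at every point, and Chamizo and C\'ordoba \cite{ChamizoCordoba} computed the box dimension of its graph. Its complex version
\begin{equation}\label{Phi}
\phi(t)=\sum_{k\in\Z}\frac{e^{-4\pi^2ik^2t}-1}{-4\pi^2k^2},\qquad t\in\R,
\end{equation}
where the term $k=0$ means $it$, has a physical meaning. De la Hoz and Vega \cite{DeLaHozVega} observed that it describes the motion of a corner of a regular polygon with many sides under the binormal flow. Banica and Vega \cite{BanicaVega} proved a limit theorem of this kind for polygonal lines.

The geometry of the trajectory $\phi(\R)$ was studied by Eceizabarrena \cite{Ece0,Ece1,Ece2}. He proved that it has no tangents and that, if $D_\alpha$ is the set of times at which $\phi$ has H\"older exponent $\alpha$, then
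\begin{equation}\label{OldBounds}
1\le\dimH\phi(\R)\le\frac43,\qquad\quad\dimH\phi(D_\alpha)\le\frac{4\alpha-2}{\alpha}\quad\Big(\frac12\le\alpha\le\frac34\Big).
\end{equation}
In \cite{Ece1} he asked for the true dimension and for the way in which the multifractality of $\phi$ passes to its image, and he pointed to the many self-intersections of the curve as an obstacle. Lind \cite{Lind} recovered the bound $4/3$ from the $p$-variation. Lai, Lau and Zhang \cite{LaiLauZhang} showed that if the terms of the series are given independent random phases, then the dimension of each fixed Borel set is almost surely multiplied by $4/3$. For $\phi$ itself we know of no published lower bound beyond \eqref{OldBounds}.

In this paper we control the overlaps of the curve at every point and every scale. This has three consequences.
\begin{itemize}
\item There is an explicit set $\cN$ of full measure such that $\dim\phi(E)=\frac43\dim E$ for \emph{all} $E\subset\cN$ (Theorem~\ref{TheoremUniform}). This is the law proved by Kaufman \cite{Kaufman} for planar Brownian motion, in the form it takes for fractional Brownian motion of index $3/4$ \cite{MonradPitt}. The equality $\dimH\phi(\R)=4/3$ is a special case.
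\item The second bound in \eqref{OldBounds} is attained for $\alpha\le2/3$, but not for $2/3<\alpha<3/4$, where the dimension is $1/(3(1-\alpha))$ (Theorem~\ref{TheoremSpectrum}).
\item The bound that Marstrand's slicing theorem gives for almost every line holds for $\phi(\cN)$ on every line, and even on every $C^1$ curve. The whole trajectory is purely unrectifiable (Theorem~\ref{TheoremCurves}).
\end{itemize}

All three follow from Proposition~\ref{PropMultiplicity}, which is proved in Sections~\ref{S_Comparison} and~\ref{S_Proof}. Small pieces of the trajectory are similar to the members of a family of curves that depends analytically on a parameter $s$. If overlaps were exponentially large, one distribution of times would have overlaps of maximal size for many values of $s$ at once. We show that, for such a distribution, the position on one of these curves almost determines the position on all the others. By analyticity it then determines the time, which is a contradiction.

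Several ideas in this scheme have a history. The passage from a large fibre to a stationary process is due to Furstenberg \cite{Furstenberg}, and bounds valid for all fibres were obtained for self-similar sets by Shmerkin \cite{Shmerkin} and Wu \cite{Wu1}. Analytic dependence on the past was used to separate cylinders of Weierstrass graphs by Ren and Shen \cite{RenShen}, and resampling of the past also appears in \cite{Liu}. The closest precedent for Section~\ref{S_Comparison} is Wu's theorem \cite{Wu2} that, in a transversal family of self-similar measures, nearby parameters cannot have the same dimension drop. His proof uses Hochman's inverse theorem \cite{Hochman}. We use instead a direct argument, which obtains translation invariance from independence as in the high entropy method of Einsiedler and Katok \cite{EinsiedlerKatok}.

It is convenient to use the variable $y=4\pi t$. Then $\phi(t)=\frac{i}{4\pi}\overline{F(y)}$, where
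\begin{equation}\label{DefF}
F(y)=y+2\sum_{k=1}^\infty\frac{e^{i\pi k^2y}-1}{i\pi k^2},\qquad\operatorname{Re}F(y)=y+\frac2\pi R(\pi y).
\end{equation}
We identify $\mathbb C$ with $\R^2$. Logarithms are in base $2$, and $c,C$ denote positive constants that may change from line to line.

\section{Hausdorff dimension}\label{S_Dimension}

The function $\phi$ behaves exceptionally near rational times, so a uniform law can only hold at times that do not approach the rationals too well or too often.

\begin{defin}
We denote by $\cN$ the set of times $t$ for which $y=4\pi t$ is irrational and has partial quotients $a_1,a_2,\dots$ that satisfy
\[
\lim_{M\to\infty}\limsup_{k\to\infty}\frac1k\sum_{i\le k,\ a_i>M}\log a_i=0.
\]
\end{defin}

This condition holds for every badly approximable $y$. By the ergodic theorem it holds for Lebesgue almost every $y$, and almost everywhere for every invariant probability of the Gauss map for which $\log a_1$ is integrable.

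\begin{thm}\label{TheoremUniform}
For every set $E\subset\cN$,
\[
\dimH\phi(E)=\frac43\dimH E .
\]
The same identity holds for the packing dimension.
\end{thm}

In particular, the times in $\cN$ at which $\phi$ visits any given point form a set of dimension zero. To see what happens outside $\cN$, we recall Jaffard's theorem \cite{Jaffard} (see also \cite{BrouckeVindas}). Let $y=4\pi t$ be irrational with convergents $p_k/q_k$, and write $|y-p_k/q_k|=q_k^{-\gamma_k}$. Then $t\in D_\alpha$, where
\begin{equation}\label{Jaffard}
\alpha=\frac12+\frac1{2\gamma},\qquad\gamma=\limsup\{\gamma_k: p_k,q_k\text{ are not both odd}\}.
\end{equation}
Moreover, $\dimH D_\alpha=4\alpha-2$ for $1/2\le\alpha\le3/4$. If $t\in\cN$, then $\log a_k=o(k)$, so $\cN\subset D_{3/4}$.

\begin{thm}\label{TheoremSpectrum}
For $\alpha\in[1/2,3/4]$,
\[
\dimH\phi(D_\alpha)=\dimH\bigcup_{\alpha'\le\alpha}\phi(D_{\alpha'})=
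\begin{cases}
\dfrac{4\alpha-2}{\alpha},&1/2\le\alpha\le2/3,\\[3mm]
\dfrac{1}{3(1-\alpha)},&2/3\le\alpha\le3/4.
\end{cases}
\]
\end{thm}

Thus the identity of Theorem~\ref{TheoremUniform} fails for $E=D_\alpha$ whenever $1/2<\alpha<3/4$. We do not know whether it holds for all subsets of $D_{3/4}$.

\subsection{Self-similarity}

Consider the periodic distributions
\[
\theta_2(v)=\sum_{k\in\Z}e^{i\pi(k+1/2)^2v},\qquad\theta_3(v)=\sum_{k\in\Z}e^{i\pi k^2v},\qquad\theta_4(v)=\sum_{k\in\Z}(-1)^ke^{i\pi k^2v}.
\]
They have continuous primitives, so their integrals against $C^1$ functions over an interval are defined by integration by parts. Translation by $1$ multiplies $\theta_2$ by $e^{i\pi/4}$ and exchanges $\theta_3$ and $\theta_4$. Taking boundary values in Jacobi's inversion formulas gives
\[
\theta_j(1/v)=e^{i\pi/4}\sqrt v\;\overline{\theta_{6-j}(v)}\qquad\text{on }(0,\infty).
\]
Let $\cT$ be the finite set of distributions $\zeta\theta_j$ and $\zeta\overline{\theta_j}$ with $\zeta^8=1$. We call $j$ the \emph{type}. The formula $\vartheta^*(v)=-v^{-1/2}\vartheta(1/v)$ for $v>0$ defines an involution of $\cT$. Hence $\vartheta\mapsto\vartheta a:=\vartheta^*(\cdot+a)$ is a permutation of $\cT$ for each $a\in\mathbb N$. We define the curves
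\[
f_{s,\vartheta}(u)=\int_0^u(1+sv)^{-3/2}\,\vartheta(v)\,dv,\qquad u,s\in[0,1],\quad\vartheta\in\cT.
\]
They are continuous in $(s,u)$ and extend holomorphically in $s$ to $\operatorname{Re}s>-1$. In particular they are uniformly bounded and uniformly Lipschitz in $s\in[0,1]$. On each interval $[k,k+1]$, the function $F$ is a translate of $f_{0,\theta_3}$ or $f_{0,\theta_4}$.

Let $g_a(u)=1/(a+u)$. For a word $w=a_1\dots a_k$ of positive integers, called digits, we put
\[
g_w=g_{a_1}\circ\dots\circ g_{a_k},\quad I_w=g_w([0,1]),\quad g_w(0)=\frac{p_w}{q_w},\quad s_w=g_{a_k}\circ\dots\circ g_{a_1}(s),
\]
and $\vartheta w=(\vartheta a_1)a_2\dots a_k$. We use the following standard facts. We have $|I_w|\le q_w^{-2}$, $\prod a_i\le q_w$ and $q_wq_{w'}\le q_{ww'}\le2q_wq_{w'}$. Denominators at least double every two digits, and at most $2q$ words have denominator $q$. Finally, $|s_w-\tilde s_w|\ge|s-\tilde s|/(4q_w^2)$.

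The next lemma is a form of Duistermaat's self-similarity \cite{Duistermaat}.

\begin{lem}\label{LemmaSelfSimilar}
Let $s,u\in[0,1]$ and $\vartheta\in\cT$. For every digit $a$ and every word $w$,
\begin{align}
f_{s,\vartheta}(g_au)&=f_{s,\vartheta}(1/a)+s_a^{3/2}f_{s_a,\vartheta a}(u),\label{OneStep}\\
f_{s,\vartheta}(g_wu)&=f_{s,\vartheta}(g_w0)+(q_w+p_ws)^{-3/2}f_{s_w,\vartheta w}(u).\label{Renormalisation}
\end{align}
Moreover,
\begin{equation}\label{Corner}
f_{s,\vartheta}(u)=c_\vartheta\sqrt u+O(u^{3/2}),
\end{equation}
where $c_\vartheta=0$ if $\vartheta$ has type $4$ and $|c_\vartheta|=2$ otherwise. The distribution $\theta_3w$ has type $4$ exactly when $p_w$ and $q_w$ are both odd.
\end{lem}

\begin{proof}
For $x>1$, the derivative of $f_{s,\vartheta}(1/x)$ is $(x+s)^{-3/2}\vartheta^*(x)$. Put $x=a+u$ and note that $a+u+s=(1+s_au)/s_a$. This gives \eqref{OneStep}, and \eqref{Renormalisation} follows by iteration.

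Next, $\vartheta^*$ is the sum of its mean and the derivative of a bounded function. The mean is $0$ if $\vartheta^*$ has type $2$, and has modulus $1$ otherwise. Integrating the same derivative from $1/u$ to $\infty$ gives \eqref{Corner}.

For the last claim, induction on the length of $w$ shows that $\theta_3w$ has type $4$ if the last convergent is odd over odd, type $2$ if the previous one is, and type $3$ otherwise.
\end{proof}

\subsection{The size of the overlaps}

For $d=0,1,2$, let $\cF_d$ be the family of maps $Pf_{s,\vartheta}$, where $P:\R^2\to\R^d$ is linear with orthonormal rows. Formula \eqref{Renormalisation} applies to them, so $\diam f(I_w)\le Cq_w^{-3/2}$ for all $f\in\cF_d$.

For an irrational $u\in(0,1)$ and $n\ge0$, let $w_n(u)$ be the shortest initial word of its continued fraction with $q^{3/2}\ge2^n$. Let $\cW_n$ be the set of these words. Thus $\cW_0$ contains only the empty word, and every $w\in\cW_n$ satisfies
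\[
|w|\le2n+1,\qquad|I_w|\le2^{-4n/3},\qquad\diam f(I_w)\le C2^{-n}.
\]
Given $f$, we say that $w$ \emph{hits} a set $B$ if $f(I_w)\cap B\neq\emptyset$. Many words with a large digit can hit the same ball, since the curve spirals at the points of type $4$. We therefore count words with a penalty.

A \emph{weight} is a function $\psi:\mathbb N\to[0,\infty)$ with $Z:=\sum_a2^{-\psi(a)}<\infty$. We put $\psi(w)=\sum\psi(a_i)$ and
\[
N_d(n)=\sup_{f\in\cF_d,\ z\in\R^d}\ \sum_{w\in\cW_n\text{ hits }B(z,2^{-n})}2^{-\psi(w)},\qquad
\beta_d=\max\Big\{0,\ \limsup_{n\to\infty}\frac{\log N_d(n)}n\Big\}.
\]
For $d=0$ every word is counted. Removing the last digit, we get for $n\ge1$
\begin{equation}\label{NZero}
N_d(n)\le N_0(n)\le Z\sum_{q_w^{3/2}<2^n}2^{-\psi(w)}\le C2^{4n/3}.
\end{equation}
The main estimate of the paper says that each new coordinate lowers the exponent by $1$, until it reaches $0$.

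\begin{prop}\label{PropMultiplicity}
For every weight and for $d=1,2$, we have $\beta_d\le\max\{0,\beta_{d-1}-1\}$. In particular, $\beta_1\le1/3$ and $\beta_2=0$.
\end{prop}

The exponents $\beta_d$ also control the overlaps inside a small interval.

\begin{lem}\label{LemmaLocal}
For every weight there is a non-decreasing function $e(m)=o(m)$, with $e\ge0$, that has the following property. If $f\in\cF_d$, $j,m\ge0$, $w\in\cW_j$ and $\diam B\le10\cdot2^{-j-m}$, then
\[
\sum_{w':\ ww'\in\cW_{j+m}\text{ hits }B}2^{-\psi(w')}\le2^{\beta_dm+e(m)}.
\]
\end{lem}

\begin{proof}
Let $x=2^{j+m}q_w^{-3/2}\le2^m$. If $x\le1$, only the empty word $w'$ can occur. Otherwise put $m'=\max\{0,\lfloor\log x\rfloor-2\}$. Each $w'$ in the sum has $q_{w'}^{3/2}\ge2^{m'}$, and without its last digit it has $q^{3/2}<2^{m'+3}$. So $w'$ is a word of $\cW_{m'}$ followed by a bounded number of digits. By \eqref{Renormalisation}, this word of $\cW_{m'}$ hits a fixed set of diameter $C2^{-m'}$ for a fixed member of $\cF_d$. The sum is therefore at most $CN_d(m')$. We conclude because $m'\le m$ and $\beta_d\ge0$.
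\end{proof}

\subsection{Proof of Theorem~\ref{TheoremUniform}}

We work with $F$ on $(0,1)$, since the other unit intervals are treated in the same way. Fix $\varepsilon>0$ and consider the weights $\psi_M(a)=2\log a\cdot\mathbf 1_{\{a>M\}}$. The points of $(0,1)$ that correspond to $\cN$ are covered by the countably many sets
\begin{equation}\label{GoodSets}
E_{M,n_0}=\{u:\psi_M(w_n(u))\le\varepsilon n\text{ for all }n\ge n_0\}.
\end{equation}
Since $\beta_2=0$, for every ball $B$ of radius $2^{-n}$ with $n\ge n_0$, the set $F^{-1}(B)\cap E_{M,n_0}$ is covered by $C_{M,\varepsilon}2^{2\varepsilon n}$ intervals of length $2^{-4n/3}$. Pulling back covers of $F(E)$, we obtain
\[
\dimH(E\cap E_{M,n_0})\le\tfrac34\big(\dimH F(E)+2\varepsilon\big).
\]
Countable stability and $\varepsilon\to0$ give $\dimH E\le\frac34\dimH F(E)$.

Conversely, $\cN\subset D_{3/4}$. So for every $\alpha<3/4$, the set $E$ is a countable union of sets on which $F$ is $\alpha$-H\"older. Hence $\dimH F(E)\le\frac43\dimH E$.

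Both arguments also apply to the upper box dimension of the pieces of a countable decomposition. This gives the result for the packing dimension. \qed

\subsection{Proof of Theorem~\ref{TheoremSpectrum}}

With $\gamma=1/(2\alpha-1)$, the claimed dimension is
\[
\delta(\gamma)=\min\Big\{\frac4{\gamma+1},\ \frac{2\gamma}{3(\gamma-1)}\Big\},\qquad\delta(\infty)=0.
\]

\emph{Upper bound.} Let $2\le\gamma'<\gamma$, or $\gamma'=2$ if $\gamma=2$. Put $A_w=q_w^{\gamma'-2}$. By \eqref{Jaffard}, an irrational point with exponent at most $\alpha$ lies, modulo $1$, in infinitely many of the intervals $g_w([0,\min\{1,2/A_w\}])$. By \eqref{Renormalisation} and \eqref{Corner}, the image of such an interval is contained in a rectangle with sides
\[
Cq_w^{-3/2}A_w^{-1/2}\qquad\text{and}\qquad Cq_w^{-3/2}A_w^{-3/2}.
\]
We can cover it by one ball of radius $Cq_w^{-(\gamma'+1)/2}$, or by $CA_w$ balls of radius $q_w^{-3(\gamma'-1)/2}$. The sums of the $\tau$-th powers of the radii are bounded by multiples of
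\[
\sum_qq^{1-\tau(\gamma'+1)/2}\qquad\text{and}\qquad\sum_qq^{\gamma'-1-3\tau(\gamma'-1)/2}.
\]
One of the two series converges if $\tau>\delta(\gamma')$. Its tails give covers, so the dimension is at most $\delta(\gamma')$. Now let $\gamma'\to\gamma$.

\emph{Lower bound.} The case $\alpha=1/2$ is trivial and the case $\alpha=3/4$ follows from Theorem~\ref{TheoremUniform}. So let $2<\gamma<\infty$, and fix $\sigma<1$. The numbers with digits at most $M$ have dimension tending to $1$ as $M\to\infty$ \cite{Jarnik}. By Frostman's lemma, for some $M$ they carry a probability $\nu$ with $\nu(I_w)\le Cq_w^{-2\sigma}$. Put
\[
n_i=2^{i^2},\qquad Q_i=2^{2n_i/3},\qquad A_i=\lceil Q_i^{\gamma-2}\rceil.
\]
We build the continued fraction of a random number $u$ in stages. Stage $i$ appends three things:
\begin{enumerate}
\item the word $w_{n_i}(u_i)$, where $u_i$ is an independent sample from $\nu$;
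\item a digit $1$ or $2$, chosen so that the resulting convergent is not odd over odd;
\item an independent digit, uniformly distributed among the integers in $[A_i,2A_i)$.
\end{enumerate}
The denominator just before step (3) is $Q_i^{1+o(1)}$. By \eqref{Jaffard}, the H\"older exponent at $u$ is $\alpha$.

Let $B$ be a ball of radius $r=2^{-n}$, with $n_i\le n<n_{i+1}$, and write $Q=Q_i$, $A=A_i$. We claim that
\begin{equation}\label{MassBound}
\Prob(F(u)\in B)\le2^{o(n)}r^{\sigma\delta(\gamma)}.
\end{equation}
Condition on the first $i-1$ stages, which form a word with denominator $2^{o(n)}$. By \eqref{Renormalisation}, and at the cost of a factor $2^{o(n)}$, we may delete this word and replace $F$ by a member of $\cF_2$. Since $\beta_2=0$ for the weight $\psi_M$, only $2^{o(n)}$ of the words in step (1) hit $B$. Each of them has probability at most $CQ^{-2\sigma}$.

Fix one of these words, and put $r_1=Q^{-3/2}A^{-1/2}$ and $r_2=(QA)^{-3/2}$. After step (2) we have $|c_\vartheta|=2$ in \eqref{Corner}. So the $A$ pieces of curve that correspond to step (3) lie within $Cr_2$ of $A$ collinear points that are $cr_2$ apart. At most $C(1+r/r_2)$ of them meet $B$.

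If $r<r_2$, we apply \eqref{Renormalisation} once more in each of these pieces. Let $n'=\lfloor\log(r_2/r)\rfloor<n_{i+1}$. Only $2^{o(n)}$ values of $w_{n'}(u_{i+1})$ are compatible with $F(u)\in B$, and each has probability at most $C(r/r_2)^{4\sigma/3}$. Altogether, $\Prob(F(u)\in B)\le2^{o(n)}\Phi(r)^\sigma$, where
\[
\Phi(r)=\begin{cases}
Q^{-2},&r\ge r_1,\\
Q^{-2}\,r/r_1,&r_2\le r\le r_1,\\
Q^{-2}A^{-1}(r/r_2)^{4/3},&r\le r_2.
\end{cases}
\]
The two terms in the definition of $\delta(\gamma)$ give $\Phi(r)\le Cr^{\delta(\gamma)}$ at $r=r_1$ and at $r=r_2$, respectively. Since $\Phi$ is a power of $r$ on each range and $0\le\delta(\gamma)\le4/3$, the same bound holds for all $r$. This proves \eqref{MassBound}. The mass distribution principle gives $\dimH\phi(D_\alpha)\ge\sigma\delta(\gamma)$, and we let $\sigma\to1$. \qed

\section{Intersections with curves}\label{S_Curves}

The absence of tangents \cite{Ece0,Ece2} does not prevent the trajectory from having a large subset in common with a smooth curve. The next theorem bounds all such intersections, as well as the level sets of $R$. By a $C^1$ curve we mean a regular $C^1$ arc in the plane.

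\begin{thm}\label{TheoremCurves}
For every $C^1$ curve $\Gamma$,
\[
\dimH(\phi(\cN)\cap\Gamma)\le\frac13,\qquad\dimH(\phi(\R)\cap\Gamma)\le\frac23.
\]
In particular, $\phi(\R)$ meets every rectifiable curve in a set of zero length. Moreover, for every $A\subset\R$,
\[
\dimH\{t\in\cN:R(4\pi^2t)\in A\}\le\frac14+\frac34\dimH A,
\]
and every level set of $R$ has dimension at most $1/2$.
\end{thm}

The value $1/3$ cannot be lowered, even for lines, by Theorem~\ref{TheoremUniform} and Marstrand's slicing theorem \cite[Chapter 10]{Mattila}. We do not know whether $2/3$ and $1/2$ are sharp. The proof uses a nonlinear version of the bound for $N_1$.

\begin{lem}\label{LemmaNonlinear}
Let $f\in\cF_2$, and let $G(u,z)$ be a real $C^1$ function on $\R\times\R^2$ with $\nabla_zG\ne0$. Put $g(u)=G(u,f(u))$. For every weight and every $\varepsilon>0$ there is $C$ such that, for all $n$ and all intervals $B$ of length $2^{-n}$,
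\[
\sum_{w\in\cW_n:\ g(I_w)\cap B\neq\emptyset}2^{-\psi(w)}\le C2^{(\beta_1+\varepsilon)n}.
\]
\end{lem}

\begin{proof}
Fix $m$, and let $w\in\cW_j$. On $I_w$, the function $g$ equals a constant plus $\xi_w\cdot f+o(2^{-j})$, uniformly in $w$ as $j\to\infty$. Here $\xi_w$ is a value of $\nabla_zG$, so $|\xi_w|\ge c$. Hence, if $j_0(m)\le j\le n-m$, a member of $\cF_1$ maps $I_w\cap g^{-1}(B)$ into an interval of length $C2^{-j-m}$, with $C$ independent of $m$. By Lemma~\ref{LemmaLocal}, passing from $\cW_j$ to $\cW_{j+m}$ multiplies the weighted number of intervals that meet $g^{-1}(B)$ by at most $C2^{\beta_1m+e(m)}$. We choose $m$ so large that this is below $2^{(\beta_1+\varepsilon)m}$, and iterate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TheoremCurves}]
A $C^1$ curve is covered by countably many graphs of $C^1$ functions over the coordinate axes. So Lemma~\ref{LemmaNonlinear} applies to the preimage of $\Gamma$, and by \eqref{DefF} it also applies to $R$.

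Take first the weights $\psi_M$. Since $\beta_1\le1/3$, the set $g^{-1}(B)\cap E_{M,n_0}$ is covered by $C2^{(1/3+2\varepsilon)n}$ intervals $I_w$ with $w\in\cW_n$. They have length at most $2^{-4n/3}$, and their images under $F$ have diameter at most $C2^{-n}$. The two statements about $\cN$ follow as in the proof of Theorem~\ref{TheoremUniform}.

For the other statements we take $\psi(a)=(1+\varepsilon)\log a$. We claim that $\beta_0\le1$ for this weight. Let $h(x)=(x+2)^{-3/2}$. For $x\in[0,1]$,
\[
\sum_{a\ge1}\frac{h(g_ax)}{a\,(a+x)^{3/2}\,h(x)}=\sum_{a\ge1}\frac1a\Big(\frac{x+2}{1+2a+2x}\Big)^{3/2}
\le\Big(\frac23\Big)^{3/2}+\sum_{a\ge2}\frac1a\Big(\frac3{2a+3}\Big)^{3/2}<0.99.
\]
Indeed, the first three terms are less than $0.545$, $0.141$ and $0.065$, and the rest add up to less than $(3/2)^{3/2}\int_3^\infty x^{-5/2}dx<0.236$. Iterating from $x=0$ gives $\sum_w2^{-\psi(w)}q_w^{-3/2}<\infty$. By \eqref{NZero} we get $N_0(n)\le C2^n$, which proves the claim.

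Proposition~\ref{PropMultiplicity} now gives $\beta_1=0$. We have $2^{-\psi(w)}\ge q_w^{-1-\varepsilon}$, and $q_w^{-3\varepsilon}\le2^{-2\varepsilon n}$ for $w\in\cW_n$. So the words $w\in\cW_n$ for which $I_w$ meets a given level set of $g$ satisfy
\[
\sum q_w^{-1-4\varepsilon}\le C2^{-\varepsilon n}.
\]
The intervals $I_w$ cover the irrational points of that level set. Since $|I_w|\le q_w^{-2}$ and $\diam F(I_w)\le Cq_w^{-3/2}$, the level set has dimension at most $1/2$ and its image has dimension at most $2/3$. Finally, a rectifiable curve is covered, up to a set of zero length, by countably many $C^1$ curves \cite[Chapter 15]{Mattila}.
\end{proof}

\section{Comparison of two curves of the family}\label{S_Comparison}

In the rest of the paper we fix a weight $\psi$ and $d\in\{1,2\}$, and write $\beta=\beta_d$. We denote Shannon entropy and mutual information by $\HH$ and $\II$. We often use that a variable with boundedly many possible values has bounded entropy. We also use Gibbs' inequality: if a random word $W$ takes values in a set $S$, then $\HH(W)\le\E\psi(W)+\log\sum_{w\in S}2^{-\psi(w)}$.

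Let $\omega$ be uniformly distributed in $[0,1)^d$ and independent of everything else. For $X\in\R^d$ and $j\ge0$, we write $[X]_j=\lfloor2^j(X+\omega)\rfloor$ for the cell of side $2^{-j}$ that contains $X$ in the shifted dyadic grid. \emph{All entropies are conditional on $\omega$.} They are then unchanged when $X$ is translated by a constant. For a $\sigma$-algebra $\cC$, the symbols $\HH_\cC$ and $\II_\cC$ denote the $\cC$-measurable quantities computed with the conditional law given $\cC$. For $v\ne0$, we denote by $P_v:\R^d\to\R^{d-1}$ an orthogonal projection along $v$.

Let $u\in(0,1)$ be a random irrational and put $W_j=w_j(u)$. Assume that $\E\psi(W_n)<\infty$, so that $\HH(W_n)<\infty$. Let $X=f(u)$ with $f\in\cF_d$. For $j\le k\le n$, Lemma~\ref{LemmaLocal} and Gibbs' inequality give
\begin{equation}\label{DefT}
T_{j,k}:=\beta(k-j)+e(k-j)+\E[\psi(W_k)-\psi(W_j)]-\HH(W_k\mid W_j,[X]_k)\ge0.
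\end{equation}
This holds for every law of $u$ and every fixed $\omega$. It also holds if $X$ is divided by a constant between $1/3$ and $3$. We measure how far the overlaps are from being maximal by the \emph{defect}
\[
\Delta_j=\Delta_j(X)=\beta j+\E\psi(W_j)-\HH(W_j\mid[X]_j).
\]
We have $\Delta_0=0$, and the chain rule gives the identity
\begin{equation}\label{Identity}
\II([X]_k;W_j\mid[X]_j)+T_{j,k}=\Delta_k-\Delta_j+e(k-j).
\end{equation}
Both terms on the left are non-negative. In particular, $\Delta_n\ge-e(n)$.

\begin{prop}\label{PropComparison}
Assume that $\beta>\beta_{d-1}-1$. For every $\eta>0$ there are $\kappa>0$ and $C_\eta$ with the following property. Let $u$ be as above and supported in an interval of length $\kappa$. Let $X=Pf_{s,\vartheta}(u)$ and $Y=Pf_{\tilde s,\vartheta}(u)$, where $s,\tilde s\in[0,1]$ are arbitrary. Then
\[
\HH([Y]_n\mid[X]_n)\le\eta n+C_\eta\big(1+\Delta_n(X)^++\Delta_n(Y)^+\big).
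\]
\end{prop}

After a rescaling, $Y-X$ is almost constant on each small interval $I_w$. By \eqref{Identity}, small defects make the fine position of $X$ and of $Y$ almost independent of $w$. If $Y-X$ were uncertain, the law of $X$ would then be almost invariant under a translation. The next lemma makes this precise at one scale.

\begin{lem}\label{LemmaTranslation}
Let $0<b<m$ be integers and $\chi>0$. Let $X,Y$ be bounded random vectors in $\R^d$, let $W$ be a discrete random variable, and let $V$ be a function of $W$. Assume that $|Y-X-V|\le2^{-2m}$ and
\[
\II([X]_{2m};W\mid[X]_0)\le2^{-2m},\qquad\II([Y]_{2m};W\mid[Y]_0)\le2^{-2m}.
\]
Put $\hat V=2^{-b}\lfloor2^bV\rfloor$, and let $\cC$ be generated by $\omega$, $[X]_0$ and $\hat V$. Suppose that, outside an event $S\in\cC$,
\begin{equation}\label{NotSaturated}
\HH_\cC\big([X]_m\mid\lfloor2^mP_vX\rfloor\big)\le\chi m\qquad\text{for all }v\ne0.
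\end{equation}
Then, with an absolute constant $C$,
\[
\HH([Y]_m\mid[Y]_b,[X]_m)\le C+C(m-b)\big(\Prob(S)+2^{\chi m-b}\big).
\]
\end{lem}

\begin{proof}
\emph{Step 1: independence.} Put $Y_1=Y-\hat V$ and $V_1=V-\hat V$. Since $\hat V$ is a function of $W$, conditioning on it does not increase the two mutual informations. After this conditioning, translation invariance allows us to replace $Y$ by $Y_1$. By Pinsker's inequality,
\begin{equation}\label{IndependentX}
\E\big\|\operatorname{Law}([X]_{2m}\mid\cC,W)-\operatorname{Law}([X]_{2m}\mid\cC)\big\|_1\le C2^{-m}.
\end{equation}
In the same way, the law of $(\omega,\hat V,[Y_1]_0;\,[Y_1]_{2m},W)$ is within $C2^{-m}$ of a law under which the last two variables are independent given the first three.

Since $|Y_1-X|\le C2^{-b}$ and the grid is random, $\Prob([Y_1]_0\ne[X]_0)\le C2^{-b}$. So we can replace $[Y_1]_0$ by $[X]_0$ in the last statement, with an error $C2^{-b}$. By the triangle inequality, a law within $\varepsilon$ of a conditionally independent one is within $4\varepsilon$ of the conditional product of its own marginals. Hence
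\begin{equation}\label{IndependentY}
\E\big\|\operatorname{Law}([Y_1]_{2m}\mid\cC,W)-\operatorname{Law}([Y_1]_{2m}\mid\cC)\big\|_1\le C2^{-b}.
\end{equation}

\emph{Step 2: invariance.} Let $U$ be independent and uniform in $[0,2^{-m})^d$. Let $\mu$ and $\nu$ be the densities of $X+U$ and $Y_1+U$ given $\cC$, and let $\mu_W$ and $\nu_W$ be their densities given $\cC$ and $W$. Moving $x$ by $C2^{-2m}$ changes the density of $x+U$ by at most $C2^{-m}$ in $L^1$. Together with \eqref{IndependentX} and \eqref{IndependentY}, this gives
\[
\E\|\mu_W-\mu\|_1+\E\|\nu_W-\nu\|_1+\E\|\nu_W-\mu_W(\cdot-V_1)\|_1\le C2^{-b}.
\]
Therefore $\E\|\mu(\cdot-V_1)-\nu\|_1\le C2^{-b}$. Let $V'$ have the same law as $V$ given $\cC$, and be conditionally independent of $(X,Y,W)$ given $\cC$. The last bound also holds for $V'-\hat V$ in place of $V_1$. So
\begin{equation}\label{Invariance}
\E\big\|\mu(\cdot-(V-V'))-\mu\big\|_1\le C2^{-b}.
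\end{equation}

\emph{Step 3: invariance is incompatible with \eqref{NotSaturated}.} Fix a conditional law given $\cC$, outside $S$, and a vector $v$ with $|v|\ge2^{1-m}$. Let $\xi=X+U$. By \eqref{NotSaturated}, $\HH_\cC([\xi]_m\mid P_v\xi)\le\chi m+C$. Let $\Gamma(P_v\xi)$ be a most likely cell of side $2^{-m}$ for $\xi$, given $P_v\xi$. By Jensen's inequality, the set $A=\{x:x\in\Gamma(P_vx)\}$ satisfies $\int_A\mu\ge c2^{-\chi m}$.

This set meets each line parallel to $v$ in a set of diameter less than $|v|$. So the translates $A+kv$, $k\ge0$, are disjoint. If $A^+$ is their union, then
\[
c2^{-\chi m}\le\int_A\mu=\int_{A^+}\mu-\int_{A^++v}\mu\le\|\mu(\cdot-v)-\mu\|_1.
\]
Comparing with \eqref{Invariance}, we obtain
\begin{equation}\label{Prediction}
\Prob(|V-V'|\ge2^{1-m})\le\Prob(S)+C2^{\chi m-b}.
\end{equation}

\emph{Step 4: conclusion.} Given $[Y]_b$ and $[X]_m$, the variable $\hat V$ has boundedly many values. So we may add it to the conditioning at a cost $C$. The conditioning then contains $\cC$, and we may add $V'$ at no cost. If $|V-V'|<2^{1-m}$, then $[X]_m$ and $V'$ leave boundedly many values for $[Y]_m$. Otherwise $[Y]_b$ leaves at most $2^{d(m-b)}$ values. The lemma follows from \eqref{Prediction}.
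\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropComparison}]
Fix $\chi\in(0,1)$ with $\chi>\beta_{d-1}-\beta$, and an integer $K$ with $\chi<1-1/K$. We will choose a large integer $\ell$, then a much larger integer $L$, and then $\kappa$. Put $m=K\ell$ and $b=m-\ell$, so that $\chi m-b\to-\infty$ as $\ell\to\infty$.

\emph{Step 1: the difference of the two curves.} Write $f=Pf_{s,\vartheta}$ and $\tilde f=Pf_{\tilde s,\vartheta}$. Then $d\tilde f=\rho\,df$, where
\[
\rho(v)=\Big(\frac{1+sv}{1+\tilde sv}\Big)^{3/2}\in\Big[\frac13,3\Big]
\]
has a uniformly bounded derivative. Let $\rho_0$ be a value of $\rho$ on the interval that supports $u$. We replace $Y$ by $Y/\rho_0$, which changes the quantities in the statement by $O(1)$.

Let $w\in\cW_i$. Integration by parts shows that $\tilde f/\rho_0-f$ oscillates by at most $C\kappa2^{-i}$ on the intersection of $I_w$ with the supporting interval. So, if $\kappa$ is small in terms of $L$, there is for every $i$ a function $V_i$ of $W_i$ such that
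\begin{equation}\label{Difference}
|Y-X-V_i|\le2^{-i-L}.
\end{equation}

\emph{Step 2: good scales.} Cut $[0,n]$ into blocks at the multiples of $L$. Let $j<n$ be a non-negative multiple of $\ell$, and let $i=L\lfloor j/L\rfloor$. We call $j$ \emph{good} if $[j,j+2m]$ is contained in one block and
\[
\II([X]_{j+2m};W_i\mid[X]_j)\le2^{-2m},\qquad\II([Y]_{j+2m};W_i\mid[Y]_j)\le2^{-2m}.
\]
We apply \eqref{Identity} to each block, add the results and use the chain rule. This gives
\[
\sum_{k=0}^{n-1}\II\big([X]_{k+1};W_{L\lfloor k/L\rfloor}\mid[X]_k\big)\le\Delta_n(X)+(n/L+1)\,e(L),
\]
and the same for $Y$. Each informational condition above involves $2m$ consecutive terms of such a sum, and each term is used for at most $2K$ values of $j$. By Markov's inequality, the number of $j$ that are not good is at most
\begin{equation}\label{BadScales}
C_\ell\Big(\Delta_n(X)^++\Delta_n(Y)^++(n/L+1)(1+e(L))\Big),
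\end{equation}
where $C_\ell$ does not depend on $L$.

\emph{Step 3: verification of \eqref{NotSaturated}.} Let $j$ be good. By \eqref{Difference}, we can apply Lemma~\ref{LemmaTranslation} to $2^jX$, $2^jY$, $W_i$ and $2^jV_i$. The shift is now $2^j\omega$ modulo $1$, which is again uniform. The $\sigma$-algebra $\cC$ is generated by the shift, $[X]_j$ and a function of $W_i$, hence of $W_j$.

Write $k=j+m$ and $\Pi=\lfloor2^kP_vX\rfloor$. Both $\HH_\cC(\Pi\mid[X]_k)$ and $\HH_\cC([X]_k\mid W_k)$ are bounded. Therefore
\begin{align*}
\HH_\cC([X]_k\mid\Pi)&\le\II_\cC([X]_k;W_j)+\HH_\cC([X]_k\mid W_j,\Pi)+C\\
&\le\II_\cC([X]_k;W_j)+\HH_\cC(W_k\mid W_j,\Pi)-\HH_\cC(W_k\mid W_j,[X]_k)+C.
\end{align*}
Since $P_vf\in\cF_{d-1}$, Lemma~\ref{LemmaLocal} and Gibbs' inequality give
\[
\HH_\cC(W_k\mid W_j,\Pi)\le\beta_{d-1}m+e(m)+\E[\psi(W_k)-\psi(W_j)\mid\cC].
\]
Let $T_\cC\ge0$ be the quantity \eqref{DefT} computed with the conditional law given $\cC$. We have shown that, for all $v$,
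\[
\HH_\cC([X]_k\mid\Pi)\le(\beta_{d-1}-\beta)m+\Lambda+C,\qquad\text{where }\Lambda:=\II_\cC([X]_k;W_j)+T_\cC\ge0.
\]
The variable $\Lambda$ does not depend on $v$. We have $\E T_\cC=T_{j,k}$, because $W_j$, $[X]_k$ and $\omega$ determine $\cC$. Also $\E\,\II_\cC([X]_k;W_j)\le\II([X]_k;W_j\mid[X]_j)$, because conditioning on a function of $W_j$ does not increase this information. By \eqref{Identity} and Markov's inequality, if $\ell$ is large, then \eqref{NotSaturated} holds outside an event $S_j\in\cC$ with
\[
\Prob(S_j)\le\frac Cm\big(\Delta_{j+m}(X)-\Delta_j(X)+e(m)\big).
\]
The right-hand side is non-negative for all $j\le n-m$. Its sum over the multiples of $\ell$ telescopes along $K$ progressions of step $m$. By \eqref{Identity}, we have $\Delta_j\ge-e(m)$ if $j\le m$, and $\Delta_j\le\Delta_n+e(m)$ if $n-m\le j\le n$. Hence
\begin{equation}\label{SumS}
\ell\sum_{j\text{ good}}\Prob(S_j)\le C\Big(K\Delta_n(X)^++2Ke(m)+\frac{e(m)}\ell\,n\Big).
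\end{equation}

\emph{Step 4: conclusion.} By the chain rule,
\[
\HH([Y]_n\mid[X]_n)\le Cm+\sum_j\HH([Y]_{j+m}\mid[Y]_{j+b},[X]_n),
\]
where $j$ runs over the multiples of $\ell$ in $[0,n)$. We bound the good terms by Lemma~\ref{LemmaTranslation} and the others by $2\ell$. In view of \eqref{BadScales} and \eqref{SumS}, the coefficient of $n$ in the resulting estimate is at most
\[
C\Big(\frac1\ell+2^{\chi m-b}+\frac{e(K\ell)}\ell\Big)+C_\ell\,\frac{1+e(L)}L .
\]
This is smaller than $\eta$ if we choose first $\ell$ and then $L$ large. All the other terms are bounded by $C_\eta(1+\Delta_n(X)^++\Delta_n(Y)^+)$.
\end{proof}

\section{Proof of Proposition~\ref{PropMultiplicity}}\label{S_Proof}

We need two more lemmas. The first says that enough curves of the family, taken together, separate points.

\begin{lem}\label{LemmaSeparation}
For every $\delta>0$ there are $J\in\mathbb N$ and $c>0$ with the following property. Let $0<\varepsilon\le1$, and let $s^1,\dots,s^J\in[0,1]$ be at mutual distances at least $\varepsilon$. If $|u-u'|\ge\delta$, then for all $P$ and $\vartheta$,
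\[
\max_i|Pf_{s^i,\vartheta}(u)-Pf_{s^i,\vartheta}(u')|\ge c\,\varepsilon^J.
\]
\end{lem}

\begin{proof}
We may assume that $d=1$ and $u'<u$. We first check that $P\vartheta$ vanishes on no interval in $(0,1)$. Otherwise it vanishes on some $I_w$, and by \eqref{Renormalisation} there is $\tilde\vartheta\in\cT$ with $P\tilde\vartheta=0$ on $(0,1)$. Then $P\tilde\vartheta^*=0$ on $(1,\infty)$, and by periodicity on $\R$. This is impossible: $P\tilde\vartheta^*=\operatorname{Re}(\zeta\tilde\vartheta^*)$ with $|\zeta|=1$, and the non-zero frequencies of $\tilde\vartheta^*$ all have the same sign.

Consider the function $G(s)=\int_{u'}^u(1+sv)^{-3/2}P\vartheta(v)\,dv$, which is holomorphic in $\operatorname{Re}s>-1$. If it vanished identically, so would all the moments $\int_{u'}^uv^kP\vartheta(v)\,dv$. Integration by parts and polynomial approximation would then show that the primitive of $P\vartheta$ is constant on $[u',u]$. We have just excluded this.

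So the functions $G$ form a compact family of non-zero holomorphic functions. Given one of them, choose a circle around $[0,1]$ on which it has no zeros. All nearby functions of the family have the same number of zeros inside this circle. After division by the corresponding linear factors, they are uniformly bounded below on the circle, hence also inside it. By compactness, there are $J$ and $c$ such that every $G$ satisfies
\[
|G(s)|\ge c\prod_{k=1}^{k_0}|s-\zeta_k|\qquad\text{on }[0,1],
\]
for some $k_0<J$ and some $\zeta_k\in\mathbb C$. At least one of the points $s^i$ is at distance at least $\varepsilon/2$ from all the $\zeta_k$.
\end{proof}

The second lemma turns a positive exponent into a stationary process.

\begin{lem}\label{LemmaStationary}
Assume that $\beta>0$. Then there are a map $P$ and an ergodic stationary process $(a_k,y_k)_{k\in\Z}$, with $y_k=(s_k,\vartheta_k,z_k)$, such that
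\[
s_k=[a_k,a_{k-1},\dots],\qquad\vartheta_{k+1}=\vartheta_ka_{k+1},\qquad z_k=Pf_{s_k,\vartheta_k}([a_{k+1},a_{k+2},\dots]).
\]
Here the brackets denote continued fractions in $(0,1)$. Moreover, $\lambda:=\frac32\,\E\log(1/s_0)$ is positive and finite, and
\begin{equation}\label{Extremal}
h_*:=\HH(a_1\mid y_0)\ge\E\psi(a_1)+\beta\lambda.
\end{equation}
\end{lem}

\begin{proof}
Along a sequence $n\to\infty$, choose $f=P_nf_{s,\vartheta}$ and $z$ for which the sum that defines $N_d(n)$ is at least $2^{\beta n-o(n)}$. Remove the last digit from each word, which costs a factor $Z$. Then keep only the words of one length $m\le2n$, which costs a factor $2n+1$. We obtain a finite set of words of length $m$ that hit $B(z,2^{-n})$, have $q_w^{3/2}<2^n$, and satisfy $\sum2^{-\psi(w)}\ge2^{\beta n-o(n)}$. This sum is at most $Z^m$, so $m\ge cn$. We may assume that $n/m\to\lambda_0$.

Choose $w=a_1\dots a_m$ from this set with probability proportional to $2^{-\psi(w)}$. Then $\HH(w)-\E\psi(w)\ge\beta n-o(n)$. For $w'=a_1\dots a_k$, put
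\[
s_k=s_{w'},\qquad\vartheta_k=\vartheta w',\qquad z_k=(q_{w'}+p_{w'}s)^{3/2}\big(z-f(g_{w'}0)\big).
\]
Since $w$ hits the ball, $|z_k|\le C$. By Lemma~\ref{LemmaSelfSimilar},
\begin{equation}\label{Recursion}
s_{k+1}=\frac1{a_{k+1}+s_k},\qquad z_k=P_nf_{s_k,\vartheta_k}(1/a_{k+1})+s_{k+1}^{3/2}z_{k+1}.
\end{equation}
The variable $y_k$ is a function of $a_1,\dots,a_k$. Therefore
\begin{equation}\label{Averages}
\frac1m\sum_{k=0}^{m-1}\big(\HH(a_{k+1}\mid y_k)-\E\psi(a_{k+1})\big)\ge\beta\lambda_0-o(1),\qquad
\frac1m\sum_{k=1}^m\frac32\log\frac1{s_k}\le\lambda_0+o(1).
\end{equation}

Now move the origin of time to a uniformly random $k\in\{0,\dots,m-1\}$. The $y_k$ lie in a compact set, and $a_k\le1/s_k$, so the resulting laws are tight by \eqref{Averages}. Along a subsequence, $P_n\to P$ and the laws converge to that of a stationary process. It satisfies $\vartheta_{k+1}=\vartheta_ka_{k+1}$, and \eqref{Recursion} with $P$ in place of $P_n$. Since $s_ks_{k+1}\le1/2$ and the $z_k$ are bounded, iterating \eqref{Recursion} gives the stated formulas for $s_k$ and $z_k$.

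By lower semicontinuity, $0<\lambda\le\lambda_0$. In particular $\E\log a_1<\infty$, and so $\HH(a_1)<\infty$. Let $\pi(a)=2^{-\psi(a)}/Z$. For a pair $(y,a)$, the quantity $\log Z-\HH(a\mid y)+\E\psi(a)$ is the relative entropy of $\operatorname{Law}(y,a)$ with respect to $\operatorname{Law}(y)\otimes\pi$. Relative entropy is jointly convex and lower semicontinuous \cite[Lemma 1.4.3]{DupuisEllis}. Hence \eqref{Averages} gives \eqref{Extremal}.

Finally, $s_0$ determines the digits $a_k$ with $k\le0$, and each digit permutes $\cT$. By \eqref{Recursion}, $y_0$ determines the whole past of the process, and hence the ergodic component. So all the terms of \eqref{Extremal} are averages over the ergodic components, and one component satisfies \eqref{Extremal} with $\lambda<\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropMultiplicity}]
Suppose that $\beta>\max\{0,\beta_{d-1}-1\}$, and take the process of Lemma~\ref{LemmaStationary}. Put $u=[a_1,a_2,\dots]$ and $W_n=w_n(u)$, and let $q_k$ be the denominators of $u$. The variables $(y_0,a_1,\dots,a_k)$ and $y_k$ determine each other, so
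\begin{equation}\label{Linear}
\HH(a_1,\dots,a_k\mid y_0)=kh_*,\qquad h_*>0.
\end{equation}
By the ergodic theorem, $\frac32\log q_k\sim\lambda k$ almost surely, and hence $|W_n|\sim n/\lambda$. For an event $\Omega$, Gibbs' inequality gives
\begin{equation}\label{SmallEvents}
\HH(a_k\mathbf 1_\Omega)\le\HH(\mathbf 1_\Omega)+\E[(1+2\log a_k)\mathbf 1_\Omega].
\end{equation}
This tends to $0$ as $\Prob(\Omega)\to0$, uniformly in $k$ and $\Omega$.

We fix the parameters in the following order.
\begin{itemize}
\item Choose $M$ such that \eqref{SmallEvents} is at most $h_*/2$ whenever $\Prob(\Omega)\le2\Prob(a_1>M)+1/M$.
\item Take $J$ from Lemma~\ref{LemmaSeparation} with $\delta=(M+1)^{-3}$.
\item Put $\tau=1/(4(J+1)\lambda)$ and $\eta=\tau h_*/(4J)$.
\item Take $\kappa$ from Proposition~\ref{PropComparison}, and $k_0$ such that $|I_w|\le\kappa$ for all words of length $k_0$.
\end{itemize}
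All the terms $o(\cdot)$ below refer to $n\to\infty$ with these parameters fixed.

\emph{Step 1: resampling the past.} Let $\cU$ be generated by $\vartheta_0$ and $u$. Let $s^1,\dots,s^J$ be copies of $s_0$ that are conditionally independent given $\cU$. The digit process has entropy $h=\HH(a_0\mid u)$, with $h_*\le h<\infty$. The ergodic theorem gives
\[
-\tfrac1n\log\Prob(a_0,\dots,a_{-n+1}\mid u)\to h>0\qquad\text{almost surely}.
\]
So the law of $s_0$ given $u$ has no atoms. The same holds given $\cU$, because $\cT$ is finite. Therefore the $s^i$ are almost surely distinct.

Let $\mathbf a^i$ be the word of the first $n$ digits of $s^i$, and let $s^i_n$ be the corresponding convergent, so that $|s^i-s_n^i|\le2^{1-n}$. We have $\HH(\mathbf a^i)=nh+o(n)$ and $\HH(\mathbf a^i\mid\cU)\ge nh-\log|\cT|$. By conditional independence,
\begin{equation}\label{PastFuture}
\II(\mathbf a^1,\dots,\mathbf a^J;\cU)\le\sum_i\big(\HH(\mathbf a^i)-\HH(\mathbf a^i\mid\cU)\big)=o(n).
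\end{equation}
Put $X^i=Pf_{s^i_n,\vartheta_0}(u)$, and let $\cG$ be generated by $\vartheta_0$, the words $\mathbf a^1,\dots,\mathbf a^J$ and the digits $a_1,\dots,a_{k_0}$. We claim that, uniformly over all functions $\Xi$ of $u$ with finite entropy,
\begin{equation}\label{Transfer}
\HH(\Xi\mid[X^i]_n,\cG)\ge\HH(\Xi\mid y_0)-o(n).
\end{equation}
Indeed, $X^i$ is within $C2^{-n}$ of $Pf_{s^i,\vartheta_0}(u)$, and $(s^i,\vartheta_0,u)$ has the law of $(s_0,\vartheta_0,u)$. Hence
\[
\HH(\Xi\mid[X^i]_n,\mathbf a^i,\vartheta_0)\ge\HH(\Xi\mid y_0)-C.
\]
Both $\Xi$ and $X^i$ are determined by $\cU$ and $\mathbf a^i$. So conditioning on the other words lowers the entropy by at most \eqref{PastFuture}. Conditioning on $a_1,\dots,a_{k_0}$ lowers it by at most $k_0\HH(a_1)$. This proves \eqref{Transfer}.

\emph{Step 2: one curve almost determines the others.} Since $|W_n|\le2n+1$, the ergodic theorem in $L^1$ gives $\E\psi(W_n)=\frac n\lambda\E\psi(a_1)+o(n)$. Let $k=\lfloor(1-\varepsilon)n/\lambda\rfloor$. Then $\Prob(|W_n|<k)\to0$, so \eqref{SmallEvents} gives $\HH(a_1,\dots,a_k\mid W_n)=o(n)$. Using \eqref{Linear} and letting $\varepsilon\to0$, we obtain $\HH(W_n\mid y_0)\ge\frac n\lambda h_*-o(n)$. Now \eqref{Transfer} and \eqref{Extremal} yield
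\[
\beta n+\E\psi(W_n)-\HH(W_n\mid[X^i]_n,\cG)\le o(n).
\]
The left-hand side is the mean of the defect $\Delta_n(X^i)$ computed with the conditional law of $u$ given $\cG$. This defect is always at least $-e(n)$, so its positive part also has mean $o(n)$. Given $\cG$, the parameters $s_n^i$ and $\vartheta_0$ are fixed, and $u$ lies in an interval of length $\kappa$. We apply Proposition~\ref{PropComparison} conditionally on $\cG$ and take the mean:
\begin{equation}\label{OneDeterminesAll}
\HH([X^i]_n\mid[X^1]_n,\cG)\le\eta n+o(n),\qquad i=1,\dots,J.
\end{equation}

\emph{Step 3: all the curves together almost determine the digits.} Let $m=\lfloor\tau n\rfloor$. For $0\le k<m$, let $G_k$ be the event that
\[
a_{k+1},a_{k+2}\le M,\qquad q_k^{2J+2}\le2^{n/2},\qquad|s^i_n-s^{i'}_n|\ge1/n\quad\text{for }i\ne i'.
\]
Almost surely $(2J+2)\log q_m\sim n/3$, and the $s^i$ are distinct. So $\Prob(G_k^c)\le2\Prob(a_1>M)+o(1)$, uniformly in $k<m$.

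Consider two outcomes in $G_k$ with the same values of $\vartheta_0$, of the $s_n^i$ and of the word $w=a_1\dots a_k$, but with different digits $a_{k+1}$. The two values of $[a_{k+1},a_{k+2},\dots]$ are at distance at least $(M+1)^{-3}$. The parameters $(s_n^i)_w$ are at mutual distances at least $1/(4nq_k^2)$. By \eqref{Renormalisation} and Lemma~\ref{LemmaSeparation}, for some $i$ the two values of $X^i$ differ by at least
\[
c\,q_k^{-3/2}(4nq_k^2)^{-J}\ge c\,n^{-J}2^{-n/2}.
\]
For large $n$ this exceeds the diameter of a cell of side $2^{-n}$. So on $G_k$, the digit $a_{k+1}$ is determined by $\cG$, the previous digits and the cells $[X^1]_n,\dots,[X^J]_n$. By the choice of $M$ and the chain rule, for large $n$,
\begin{equation}\label{AllDetermineDigits}
\HH(a_1,\dots,a_m\mid[X^1]_n,\dots,[X^J]_n,\cG)\le\sum_{k<m}\HH(a_{k+1}\mathbf 1_{G_k^c})\le\frac{h_*}2m.
\end{equation}

Combining \eqref{Linear}, \eqref{Transfer}, \eqref{OneDeterminesAll} and \eqref{AllDetermineDigits}, we obtain
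\[
h_*m-o(n)\le\HH(a_1,\dots,a_m\mid[X^1]_n,\cG)\le\frac{h_*}2m+J\eta n+o(n)=\frac34h_*m+o(n).
\]
This is false for large $n$. Hence $\beta_d\le\max\{0,\beta_{d-1}-1\}$. Since $\beta_0\le4/3$ by \eqref{NZero}, it follows that $\beta_1\le1/3$ and $\beta_2=0$.
\end{proof}

\end{document}
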